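\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb, amsfonts}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{con}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Random Diophantine equations with infinitely many solutions}
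\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11D72 (11D45, 14G05, 14G12)}
\keywords{Hasse principle, Fano hypersurfaces, rational points, rational curves}

\begin{document}

\begin{abstract}
We prove that $100\%$ of the everywhere locally soluble hypersurfaces of degree $d\geq 3$ in $\PP^n$ over $\QQ$ have infinitely many rational points, provided that $n\geq 8d^2\log d$. Earlier results with this conclusion require exponentially many variables. We also prove an analogue for hypersurfaces of large degree with coefficients $\pm1$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

There are two standard ways to choose a hypersurface of degree $d$ in $\PP^n$ over $\QQ$ at random. In the \emph{large box model}, $d$ and $n$ are fixed and the coefficients are integers of size at most $H\to\infty$. Poonen and Voloch \cite{PV} conjectured that $100\%$ of these hypersurfaces satisfy the Hasse principle when $n\geq d$. This was proved by Browning, Le Boudec and Sawin \cite{BLS}, apart from the case of cubic surfaces, which is due to Browning and Zanoli \cite{BZ}. In the \emph{large degree model}, the coefficients are $\pm1$ and $d\to\infty$. Here Browning and Sawin \cite{BS} have shown that almost all hypersurfaces have a rational point when $n\geq d+\log d$, and their conjecture that almost all are smooth has been proved by Ono and Swaminathan \cite{OS}.

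Much more is expected than the existence of one point. A conjecture of Colliot-Th\'el\`ene predicts that the rational points on a smooth Fano hypersurface of dimension at least $3$ are dense in its adelic points. However, the moment calculations in \cite{BLS, BS, BZ} concern points whose height is bounded in terms of $d$, $n$ and $H$, and so they find only finitely many points on each hypersurface. Birch's theorem \cite{birch} gives infinitely many on every smooth, everywhere locally soluble hypersurface with $n\geq (d-1)2^d$. Its refinements \cite{BP, DW} still need exponentially many variables, as does the work of Brandes \cite{brandes} on linear subspaces. Quadratically many variables suffice for diagonal equations (see Wooley \cite{wooley} for lines), and over $\mathbb{F}_q(t)$ for suitable $q$ by work of Hase-Liu \cite{HL}. Over $\QQ$, we know of no result that gives infinitely many rational points on even a positive proportion of hypersurfaces, unless $n$ is exponentially large in terms of $d$.

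In this paper we obtain such a result for $100\%$ of the everywhere locally soluble hypersurfaces, in polynomially many variables. Put $N=\binom{n+d}{d}$ and identify integral forms of degree $d$ in $n+1$ variables with $\ZZ^N$. We write $|f|$ for the maximum norm of $f$ and $V_f\subset \PP^n$ for the hypersurface $f=0$. Consider the ratio
$$
\varrho_{d,n}^{\infty}(H)=
\frac{\#\{f\in \ZZ^N : |f|\leq H,~ V_f(\QQ) \text{ is infinite}\}}
{\#\{f\in \ZZ^N : |f|\leq H,~ V_f(\mathbf{A}_\QQ)\neq\emptyset\}}.
$$
By \cite[Theorem 3.6]{PV}, the denominator has order $H^N$ when $n,d\geq 3$.

\begin{theorem}\label{t:main}
For $d\geq 3$ and $n\geq 8d^2\log d$, we have
$$
\lim_{H\to\infty}\varrho_{d,n}^{\infty}(H)=1.
$$
\end{theorem}

The points that we find lie on a rational curve, and they can be made to satisfy local conditions. Call $U=\prod_v U_v\subset \PP^n(\mathbf{A}_\QQ)$ a \emph{basic open set} if $U_\infty$ is open and semi-algebraic, each $U_p$ is open and compact, and $U_p=\PP^n(\QQ_p)$ for all but finitely many $p$. Let $\cE(U)$ be the set of $f\in\ZZ^N$ for which $V_f$ contains no curve $C\cong \PP^1_\QQ$ of degree $d!$ with $C(\QQ)\cap U\neq\emptyset$. If there is such a curve then $C(\QQ)\cap U$ is infinite, by weak approximation on $\PP^1$. Hence Theorem \ref{t:main} follows on taking $U=\PP^n(\mathbf{A}_\QQ)$ in the next result.

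\begin{theorem}\label{t:curves}
Let $d\geq 3$ and $n\geq 8d^2\log d$, and let $U$ be a basic open set. Then
$$
\#\{f\in \cE(U) : |f|\leq H,~ V_f(\mathbf{A}_\QQ)\cap U\neq \emptyset\}=o(H^N),
$$
as $H\to \infty$.
\end{theorem}

The only local hypothesis here is the existence of points. Lines would not give such a statement, since for even $d$ there is an open set of real forms whose zero locus is non-empty but misses a hyperplane. We use the degree $d!$ because curves of this degree are available over every completion where there is a point.

In the large degree model lines do suffice. Let $\mathbb{B}_{d,n}$ be the set of hypersurfaces of degree $d$ in $\PP^n$ with all coefficients in $\{-1,+1\}$, and let $r_{d,n}^{(k)}$ be the proportion of them that contain a $k$-plane defined over $\QQ$.

\begin{theorem}\label{t:signs}
For each $k\geq 1$ there is a constant $C_k$ such that
$$
r_{d,n}^{(k)}=1+O_k\left((3/4)^d\right),
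$$
for $d\geq 2$ and $n\geq C_kd^{k+1}\log d$. In particular, as $d\to\infty$ with $n\geq C_1d^2\log d$, almost all $V\in \mathbb{B}_{d,n}$ have infinitely many rational points.
\end{theorem}

We do not prove that the rational points are Zariski dense, and our method does not reach the whole Fano range. Indeed, there are about $B^{(n+1)(e+1)}$ parametrised curves of degree $e$ with coefficients of size $B$, and heuristically each lies on $V_f$ with probability $(HB^d)^{-(de+1)}$. This suggests that one needs $(n+1)(e+1)>d(de+1)$, so that the range in Theorem \ref{t:curves} should be optimal up to a factor $O(\log d)$.

\begin{con}
Theorem \ref{t:curves} holds for all $n\geq d^2$.
\end{con}

The proofs are completed in Section \ref{s:proofs}. For Theorem \ref{t:curves} we must solve the $d\cdot d!+1$ equations that express an identity $f(\phi(t))=0$, using only $O(d^2\log d)$ polynomials $\phi_i(t)$. Local solutions are constructed in Section \ref{s:local} by smoothing a comb of conjugate lines. This is an explicit case of the technique of Koll\'ar, Miyaoka and Mori \cite{KMM}, as applied over local fields by Koll\'ar \cite{kollar}. In Section \ref{s:moments} we compare the number of global solutions with a localised count, following the strategy of \cite{BLS}. The new feature is that $O(d^2)$ coordinates of $\phi$ are fixed to be monomials in $t$. This allows us to isolate a part $h+\sum g_iy_i$ of $f(\phi)$ which is linear in the other coordinates $y_i$, and in which $h$ and the $g_i$ are independent random polynomials. Averaging over them removes all the non-linear terms, much as in the leftover hash lemma \cite{ILL}. (Setting aside some coefficients to gain independence is also a feature of Poonen's sieve \cite{poonen}.) We are left with a bilinear problem about products of polynomials, which is solved in Section \ref{s:products}. Theorem \ref{t:signs} is much easier, and is proved by adapting the second moment argument of \cite{BS}.

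Throughout the proof of Theorem \ref{t:curves} we put
$$
e=d!,\qquad D=(d-1)e,\qquad r=de+1,\qquad L=d+2.
$$
For a ring $\mathsf{A}$, we write $\mathsf{A}[t]_m$ for the polynomials of degree at most $m$, and we identify $\mathsf{A}[t]_{de}$ with $\mathsf{A}^r$. We set $\ee(x)=\exp(2\pi i x)$, and $\|x\|$ is the distance from $x$ to $\ZZ$.

\section{Local solubility}\label{s:local}

In this section we show that a sufficiently general hypersurface with a local point contains an unobstructed rational curve of degree at most $e$. Let $k$ be a completion of $\QQ$. For $\phi\in k[t]_e^{n+1}$, let $\phi(\infty)\in k^{n+1}$ be the coefficient of $t^e$. Given $U\subset \PP^n(k)$, we write $\phi(\infty)\in U$ if this vector is non-zero and represents a point of $U$.

\begin{definition}
Let $f$ be a form of degree $d$ over $k$ and let $\Lambda\subset k^{n+1}$ be a subspace. A \emph{regular zero} of $f$ in $\Lambda$ is a zero of the map
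$$
\Lambda\otimes k[t]_e\to k[t]_{de},\qquad \phi\mapsto f(\phi),
$$
at which the derivative of this map is surjective.
\end{definition}

By the implicit function theorem, regular zeros persist under small perturbations of the map. Let $\Lambda_0$ be the span of the first $d+1$ coordinate vectors.

\begin{lemma}\label{l:comb}
There is a non-zero integer polynomial $\Delta$ in the coefficients of $f$ with the following property. Let $f$ be defined over $k$ with $\Delta(f)\neq0$, and let $U\subset \PP^n(k)$ be an open set meeting $V_f(k)$. Then there exist $x\in k^{n+1}\setminus\Lambda_0$ and a regular zero $\phi$ of $f$ in $\Lambda_0+kx$ with $\phi(\infty)\in U$.
\end{lemma}

\begin{proof}
Write
$$
f(x+uw)=\sum_{j=0}^d u^jf_j(x;w),
$$
where $f_j$ has degree $j$ in $w$. The pairs $(f,x)$ with $x\in\PP^n\setminus \PP(\Lambda_0)$ and $f(x)=0$ form an irreducible variety, which dominates the space of forms. Call such a pair \emph{good} if the $d$ hypersurfaces $f_j(x;w)=0$, for $1\leq j\leq d$, meet transversally in $\PP(\Lambda_0)\cong\PP^d$. This is a Zariski open condition. It is non-empty, because for fixed $x$ the restrictions of the $f_j(x;\cdot)$ to $\Lambda_0$ can be prescribed arbitrarily. We may therefore choose $\Delta$ so that, whenever $\Delta(f)\neq0$, the hypersurface $V_f$ is smooth and its good points form a dense open subset. A non-empty open subset of $V_f(k)$ is then Zariski dense, so there is a good point $x\in V_f(k)\cap U$. We fix a vector representing it and put $\Lambda=\Lambda_0+kx$.

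By B\'ezout's theorem, the intersection in $\PP(\Lambda_0)$ is the spectrum of an \'etale $k$-algebra $K$ of degree $d!=e$. On choosing an affine chart that contains it, we obtain a zero $w$ of the map
$$
(f_1(x;\cdot),\dots,f_d(x;\cdot)):\Lambda_0\otimes K\to K^d
$$
at which the derivative is surjective. Write $K=k[\theta]$, where $\theta$ has monic minimal polynomial $\pi(t)$ of degree $e$. For $x'\in\Lambda$, $w'\in\Lambda_0\otimes K$ and $\eta\in k$, put
$$
\psi(t)=x'+\eta \Tr_{K/k}\left(\frac{w'}{t-\theta}\right),\qquad \phi=\pi\psi.
$$
Then $\phi\in\Lambda\otimes k[t]_e$ depends linearly on $(x',w')$, and $\phi(\infty)=x'$.

The partial fraction expansion
$$
\frac{F(t)}{\pi(t)^d}=c_0+\sum_{j=1}^d\Tr_{K/k}\left(\frac{c_j}{(t-\theta)^j}\right)
$$
defines a linear isomorphism $F\mapsto (c_0,\dots,c_d)$ from $k[t]_{de}$ to $k\times K^d$. We apply it to $F=f(\phi)$, for which the left hand side is $f(\psi)$ and $c_0=f(x')$. Let $\theta_1$ be a root of $\pi$, let $w_1'$ be the corresponding image of $w'$, and put $u=t-\theta_1$. Then $\psi=x'+\eta\rho(u)+\eta u^{-1}w_1'$ for a power series $\rho$ whose coefficients are linear in $w'$. Hence
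$$
f(\psi)=\sum_{i=0}^d\eta^iu^{-i}f_i\left(x'+\eta\rho(u);w_1'\right).
$$
Taking the coefficient of $u^{-j}$, we find that $c_j=\eta^j(f_j(x';w')+\eta R_j)$ for $1\leq j\leq d$, where $R_j$ is a polynomial function of $(x',w',\eta)$. Consider the map
$$
\Psi_\eta(x',w')=\left(f(x'),~ f_1(x';w')+\eta R_1,~\dots,~f_d(x';w')+\eta R_d\right).
$$
We have $\Psi_0(x,w)=0$. The derivative of $\Psi_0$ at this point is block triangular, and it is surjective, since $\nabla f(x)$ restricts to the non-zero linear form $f_1(x;\cdot)$ on $\Lambda_0$. Thus for small $\eta\neq0$ there is a zero of $\Psi_\eta$ near $(x,w)$ at which the derivative is surjective. As $f(\phi)$ and $\Psi_\eta$ differ by an invertible linear map, the corresponding $\phi$ is a regular zero. Finally, $\phi(\infty)=x'$ is close to $x$, and so belongs to $U$.
\end{proof}

We next arrange for the subspace to be the same at several places.

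\begin{lemma}\label{l:subspace}
Let $S$ be a finite set of places. For $v\in S$, let $f_v$ be a form over $\QQ_v$ with $\Delta(f_v)\neq0$, and let $U_v\subset\PP^n(\QQ_v)$ be an open set meeting $V_{f_v}(\QQ_v)$. Then there is a subspace $\Lambda\subset\QQ^{n+1}$ of dimension $d+2$ such that each $f_v$ has a regular zero $\phi_v$ in $\Lambda\otimes\QQ_v$ with $\phi_v(\infty)\in U_v$.
\end{lemma}

\begin{proof}
Let $x_v$ be the vector from Lemma \ref{l:comb}. Choose $x\in\QQ^{n+1}$ very close to $x_v$ for every $v\in S$, and put $\Lambda=\Lambda_0+\QQ x$. There is an automorphism $M_v$ of $\QQ_v^{n+1}$, close to the identity, which fixes $\Lambda_0$ pointwise and sends $x_v$ to $x$. The form $f_v\circ M_v$ is close to $f_v$, so it has a regular zero in $\Lambda_0+\QQ_vx_v$ near the one from Lemma \ref{l:comb}. We take $\phi_v$ to be its image under $M_v$.
\end{proof}

\section{Sums of products of polynomials}\label{s:products}

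Our first result shows that a small set of monomials generates all the powers of $t$ that we shall need.

\begin{lemma}\label{l:basis}
There is a set $A\subset\{0,\dots,e\}$, containing $0$, $1$, $e-1$ and $e$, such that $\#A\leq d^2-d+2$ and every integer in $[0,D]$ is a sum of exactly $d-1$ elements of $A$.
\end{lemma}

\begin{proof}
Let $A$ consist of the integers $u\cdot j!$ and $e-u\cdot j!$, for $1\leq j\leq d-1$ and $0\leq u\leq j$. Fix $0\leq m\leq d-1$. Using the factorial number system, we see that the sums
$$
\sum_{1\leq j\leq m}(e-u_j\cdot j!)+\sum_{m<j\leq d-1}u_j\cdot j!\qquad (0\leq u_j\leq j)
$$
run over all integers from $me-(m+1)!+1$ to $(m+1)e-(m+1)!$. The first of these intervals starts at $0$, the last ends at $D$, and there are no gaps between consecutive ones.
\end{proof}

Since $0,e\in A$, it also follows that every integer in $[0,de]$ is a sum of exactly $d$ elements of $A$.

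Let $\mathsf{A}$ be $\ZZ$ or $\ZZ/q\ZZ$. We call a finitely supported random variable in $\mathsf{A}$ \emph{positive definite} if its Fourier transform is non-negative. Suppose that $\xi$ is a vector with independent positive definite entries, and that $M$ is a fixed matrix. Then $M\xi$ also has non-negative Fourier transform, and Fourier inversion gives
\begin{equation}\label{eq:pos}
\Prob(M\xi=w)\leq \Prob(M\xi=0),
\end{equation}
for every $w$. In particular, replacing some entries of $\xi$ by $0$ cannot decrease $\Prob(M\xi=0)$.

The next lemma is the key estimate of the paper. It reduces $r$ coupled bilinear equations to a single one, using a number of terms that is only logarithmic in $e$. Put
$$
s_0=L\lfloor 2d\log_2d+2\rfloor.
$$

\begin{lemma}\label{l:triangular}
Let $\gamma$ and $\zeta$ be positive definite random variables in $\mathsf{A}$, and put
$$
\omega=\Prob(\gamma_1\zeta_1+\dots+\gamma_L\zeta_L=0),
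$$
where the $\gamma_l$ and $\zeta_l$ are independent copies of them. Let $s\geq s_0$. Suppose that $g_1,\dots,g_s\in\mathsf{A}[t]_D$ and $z_1,\dots,z_s\in \mathsf{A}[t]_e$ have independent coefficients, distributed as $\gamma$ and $\zeta$ respectively. Then
$$
\Prob(g_1z_1+\dots+g_sz_s=0)\leq\omega^r.
$$
\end{lemma}

\begin{proof}
We divide $\{0,\dots,de\}$ into consecutive intervals, which we call runs. The run starting at $k_0$ consists of the integers $k=k_0+i$ with
$$
0\leq i\leq
\begin{cases}
\min\{k_0,e/2\} & \text{if } k_0\leq D,\\
(de-k_0)/2 & \text{if } k_0>D.
\end{cases}
$$
For such $k$ we put
$$
b(k)=\min\{k_0,D\}-i,\qquad j(k)=k-b(k)=\max\{0,k_0-D\}+2i.
$$
Then $0\leq b(k)\leq D$ and $0\leq j(k)\leq e$, and $b$ is strictly decreasing on each run.

The runs with $k_0<e/2$ start at $0,1,3,7,\dots$, so there are at most $\log_2e$ of them. At most $2d-2$ runs have $e/2\leq k_0\leq D$. Each run with $k_0>D$ takes at least half of the remaining integers, so there are at most $1+\log_2e$ of these. Since $e=d!\leq 2(d/2)^d$, the total number of runs is at most $2d\log_2d+2$. We can therefore assign $L$ of the indices $1,\dots,s$ to each run, with no index used twice. Let $i(k,1),\dots,i(k,L)$ be the indices assigned to the run containing $k$, listed in an order that depends only on the run.

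Let $\gamma_{k,l}$ be the coefficient of $t^{b(k)}$ in $g_{i(k,l)}$. These are distinct coefficients, and hence independent. Put
$$
G_k=\sum_{k'\leq k}\sum_{l=1}^L\gamma_{k',l}\,t^{b(k')}z_{i(k',l)},\qquad p_k=\Prob(t^{k+1}\mid G_k),
$$
with $G_{-1}=0$ and $p_{-1}=1$. On conditioning on the $z_i$ and applying \eqref{eq:pos}, we see that the probability in the lemma is at most $\Prob(G_{de}=0)=p_{de}$. It therefore suffices to prove that $p_k\leq\omega p_{k-1}$ for $0\leq k\leq de$.

Let $\zeta_l$ be the coefficient of $t^{j(k)}$ in $z_{i(k,l)}$. It enters $G_k$ only through the terms $\gamma_{k',l}\zeta_lt^{b(k')+j(k)}$, with $k'\leq k$ in the same run as $k$. The exponent exceeds $k$ unless $k'=k$. Thus the coefficients of $1,t,\dots,t^{k-1}$ in $G_k$ do not involve $\zeta_1,\dots,\zeta_L$, and the coefficient of $t^k$ is $\sum_l\gamma_{k,l}\zeta_l$ plus a term that does not involve them. We condition on all the other variables and apply \eqref{eq:pos}. This gives
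$$
p_k\leq\Ex\left(\omega_k\mathbf{1}_{t^k\mid G_k}\right),\qquad\text{where }
\omega_k=\Prob\Big(\sum_l\gamma_{k,l}\zeta_l=0~\Big|~\gamma_{k,1},\dots,\gamma_{k,L}\Big).
$$
Next, we condition on $\gamma_{k,1},\dots,\gamma_{k,L}$ and all the $z_i$. This fixes both $\omega_k$ and $G_k-G_{k-1}$. By \eqref{eq:pos}, applied to the $\gamma_{k',l}$ with $k'<k$, we may replace the event $t^k\mid G_k$ by $t^k\mid G_{k-1}$. The latter event is independent of $\omega_k$, and $\Ex\omega_k=\omega$. Hence $p_k\leq \omega p_{k-1}$.
\end{proof}

We now specialise to the distributions that arise in Section \ref{s:moments}. For a positive integer $X$, let $\cT(X)$ be the distribution of the difference of two independent uniform elements of $\{1,\dots,X\}$. It gives mass $(X-|x|)/X^2$ to each integer $|x|<X$. It is positive definite, and its Fourier transform at $\beta$ is at most $(2X\|\beta\|)^{-2}$.

Fix positive integers $\kappa$ and $T$. Let $H$ be a large integer, let $B$ be a multiple of $T^2$ with $H^{1/2}\leq B\leq 2H^{1/2}$, and put
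$$
G=HB^{d-1},\qquad R=HB^d.
$$
Let $c_0,\dots,c_d$ be independent with distribution $\cT(\kappa H)$. We take
\begin{equation}\label{eq:gamma}
\gamma=c_0+Bc_1+\dots+B^{d-1}c_{d-1},\qquad \zeta\sim\cT(B/T^2).
\end{equation}
For $g\in\ZZ[t]_D$ and $z\in\ZZ[t]_e$ with independent coefficients distributed as $\gamma$ and $\zeta$, define
$$
\Theta(\alpha)=\Ex\,\ee(\alpha\cdot gz),\qquad \alpha=(\alpha_0,\dots,\alpha_{de})\in(\RR/\ZZ)^r.
$$
Conditioning on $z$ shows that $0\leq\Theta\leq1$.

\begin{lemma}\label{l:theta}
The following hold, with constants depending only on $d$, $\kappa$ and $T$.
\begin{enumerate}
\item[(i)] $\Prob(c_0+Bc_1+\dots+B^dc_d=w)\ll R^{-1}$ for every $w\in\ZZ$.
\item[(ii)] $\int\Theta(\alpha)^{s_0}\,\mathrm{d}\alpha\ll R^{-r}$.
\item[(iii)] For each $\lambda>0$ there is a positive integer $Q$ with the following property, for all large $H$. If $\Theta(\alpha)\geq\lambda$, then for every $k$ there is an integer $1\leq q'\leq Q$ with $\|q'\alpha_k\|\leq Q/R$.
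\end{enumerate}
\end{lemma}

\begin{proof}
In (i), the equation determines $c_0,\dots,c_{d-1}$ in turn modulo $B$, and then determines $c_d$. Thus there are $O((H/B)^d)$ solutions, each of probability $O(H^{-d-1})$. In the same way, $\gamma$ takes each value with probability $O(G^{-1})$.

The integral in (ii) equals $\Prob(\sum_{i\leq s_0} g_iz_i=0)$. By Lemma \ref{l:triangular}, it suffices to prove that $\omega\ll R^{-1}$. Suppose that $(\zeta_1,\dots,\zeta_L)=m\xi$, where $m\geq1$ and $\xi$ is primitive, and suppose without loss of generality that $|\xi|=|\xi_1|$. If $\sum\gamma_l\xi_l=0$, then $\gamma_2,\dots,\gamma_L$ determine $\gamma_1$, and they lie in a lattice of index $|\xi|$ containing $|\xi|\ZZ^{L-1}$. Since $|\gamma_l|\ll G$ and $|\xi|\leq G$, this has probability $O(G^{-1}|\xi|^{-1})$. Allowing for the zero vector, we get
$$
\omega\ll B^{-L}+\frac{1}{GB^L}\sum_{m\leq B}\ \sum_{0<|\xi|\leq B/m}\frac{1}{|\xi|}\ll B^{-L}+\frac1{GB}\ll\frac1R,
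$$
since $L\geq3$ and $B^L\asymp R$.

For (iii) we allow constants to depend on $\lambda$. Let $\chi(\beta)=\Ex\,\ee(\beta\gamma)$. If $\chi(\beta)\geq\lambda/2$, then $\|B^j\beta\|\ll H^{-1}$ for $0\leq j\leq d-1$. Since $B=o(H)$, it follows that $\|B^{j+1}\beta\|=B\|B^j\beta\|$ for these $j$, whence $\|\beta\|\ll G^{-1}$.

For fixed $z$, the mean of $\ee(\alpha\cdot gz)$ is a product of factors in $[0,1]$, one for each coefficient of $g$. Hence $\Theta(\alpha)$ does not decrease if we replace all but one of these coefficients by $0$, and we may then do the same for $z$. Thus $\Theta(\alpha)\geq\lambda$ implies that $\Ex\chi(\alpha_k\zeta)\geq\lambda$ for every $k$. It follows that there are $\gg B$ integers $x\in[-B,B]$ with $\|\alpha_kx\|\ll G^{-1}$. Two of them differ by some $1\leq q'\ll1$, so that $\|q'\alpha_k\|\ll G^{-1}=o(B^{-1})$. Two of them differ by $mq'$ for an integer $m\asymp B$. Therefore $m\|q'\alpha_k\|=\|mq'\alpha_k\|\ll G^{-1}$, which gives $\|q'\alpha_k\|\ll R^{-1}$.
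\end{proof}

\section{The first and second moments}\label{s:moments}

\subsection*{The large box model}

Let $d$, $n$ and $U$ be as in Theorem \ref{t:curves}, and let $P\geq2$ be an integer. Let $S$ be a finite set of places containing $\infty$, all primes $p\leq P$, and all $v$ with $U_v\neq\PP^n(\QQ_v)$. For a subset $\Omega$ of $\RR^N\times\prod_{p\in S}\ZZ_p^N$, we put
$$
\Omega(H)=\{f\in\ZZ^N : (f/H,(f)_{p\in S})\in\Omega\}.
$$
We fix a point $(f_v)_{v\in S}$ of this product that satisfies the hypotheses of Lemma \ref{l:subspace}. We assume here that the subspace $\Lambda$ from that lemma is spanned by the first $d+2$ coordinate vectors.

Let $A$ be as in Lemma \ref{l:basis}, and name the variables $y_1,\dots,y_s$, $(x_a)_{a\in A}$ and $(x_a')_{a\in A}$, in this order. For $d\geq 3$ we have
$$
s_0+2\#A\leq 2d(d+2)\log_2d+2d^2+8\leq 8d^2\log d\leq n.
$$
Thus $s=n+1-2\#A\geq s_0+1$, and in particular $s\geq d+2$. For a vector $y$ of $s$ polynomials of degree at most $e$, and scalars $u,u'$, put
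$$
\Phi(y;u,u')=\left(y,(ut^a)_{a\in A},(u't^a)_{a\in A}\right),\qquad F_f(y;u,u')=f(\Phi(y;u,u')).
$$

We first perturb the local solutions. After scaling, the regular zero $\phi_p$ has coefficients in $\ZZ_p$, and it has the form $\Phi(y;0,0)$. Let $W$ be a sufficiently large power of $\prod_{p\in S}p$. By the implicit function theorem, for each $p\in S$ there is a zero $y_p\in\ZZ_p[t]_e^s$ of $F_{f_p}(\cdot\,;W,0)$ at which the derivative is surjective, with $\Phi(y_p;W,0)(\infty)\in U_p$. Similarly $F_{f_\infty}(\cdot\,;0,\eta)$ has such a zero for small $\eta>0$. Multiplying by $W/\eta$, we obtain a zero $y_\infty$ of $F_{f_\infty}(\cdot\,;0,W)$ at which the derivative is surjective, with $\Phi(y_\infty;0,W)(\infty)\in U_\infty$.

Let $T$ be a large power of $\prod_{p\in S}p$. Choose $y_*\in\ZZ[t]_e^s$ congruent to $y_p$ modulo $T\ZZ_p$ for each $p\in S$. Let $\cB$ be a half-open cube with centre $y_\infty$ and side $1/T$. For a multiple $B$ of $T^2$, put
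$$
\mathcal{Y}=\{y\in\ZZ[t]_e^s : y\equiv y_*\bmod T,~ y/B\in\cB\}.
$$
We fix $T$ so large that $\Phi(y;W,WB)(\infty)\in U_v$ for all $v\in S$ and $y\in\mathcal{Y}$, once $B$ is large.

By the implicit function theorem with parameters, there are a constant $c>0$ and a bounded open neighbourhood $\cN=\prod_{v\in S}\cN_v$ of $(f_v)$ such that
\begin{align}
\vol\{\xi\in\cB : |F_f(\xi;0,W)|\leq\delta\}&\geq c\delta^r, \label{eq:real}\\
\vol\{y\in y_*+T\ZZ_p[t]_e^s : F_f(y;W,0)\equiv0\bmod p^j\}&\geq cp^{-jr}. \label{eq:padic}
\end{align}
Here \eqref{eq:real} holds for $f\in\cN_\infty$ and $0<\delta\leq1$, and \eqref{eq:padic} holds for $p\in S$, $f\in\cN_p$ and $j\geq0$. Fix an integer $\kappa$ with $\cN_\infty\subset[-\kappa/2,\kappa/2]^N$. From now on, implied constants may depend on all the data chosen so far, but not on the parameters introduced next.

Let $0<\lambda<1$ and let $Q$ be given by Lemma \ref{l:theta}(iii). Put
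$$
q=Q!\,W^{d-1}T^2,\qquad \delta=\frac{\lambda}{2\pi rQ}.
$$
Let $H$ be an integer that is sufficiently large in terms of $\lambda$, let $B$ be the least multiple of $q$ with $B\geq H^{1/2}$, and let $R=HB^d$. We abbreviate $F_f(y;W,WB)$ to $F_f(y)$. Put $M=\lfloor\delta R/q\rfloor$, and let $\nu$ be the probability distribution on $\ZZ^r$ whose coordinates are independent and distributed as $q$ times a $\cT(M)$ variable. For $y$ uniform in $\mathcal{Y}$, we define
$$
Z_f=\Prob_y(F_f(y)=0),\qquad Z_f^{\mathrm{loc}}=\Ex_y\,\nu(F_f(y)).
$$
The coordinates of $\Phi(y;W,WB)$ include $W$, $Wt$, $Wt^{e-1}$ and $Wt^e$. Hence it defines a closed embedding $\PP^1_\QQ\to\PP^n$ of degree $e$, which sends $\infty$ into $U$. Therefore
\begin{equation}\label{eq:zero}
Z_f=0\quad\text{for all } f\in\cE(U).
\end{equation}

We now isolate the linear part of $F_f$. By Lemma \ref{l:basis}, for $0\leq a\leq D$ and $0\leq j\leq d-1$ we can choose a monomial $\mathfrak{m}_{a,j}$ of degree $d-1$ in the variables $x,x'$, which has degree $j$ in $x'$ and takes the value $W^{d-1}B^jt^a$ at $\Phi(y;W,WB)$. Similarly, for $0\leq k\leq de$ and $0\leq j\leq d$ we can choose a monomial $\mathfrak{n}_{k,j}$ of degree $d$ in $x,x'$, which has degree $j$ in $x'$ and takes the value $W^dB^jt^k$. All these monomials are distinct. Let $c_{i,a,j}$ and $c_{k,j}$ be the coefficients of $y_i\mathfrak{m}_{a,j}$ and $\mathfrak{n}_{k,j}$ in $f$, and put
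$$
g_i=\sum_{a=0}^{D}\Big(\sum_{j=0}^{d-1}B^jc_{i,a,j}\Big)t^a,\qquad h=\sum_{k=0}^{de}\Big(\sum_{j=0}^dB^jc_{k,j}\Big)t^k.
$$
Then
\begin{equation}\label{eq:split}
F_f(y)=W^dh+W^{d-1}\sum_{i=1}^sg_iy_i+F^*(y),
\end{equation}
where $F^*$ depends only on the remaining coefficients of $f$.

Our first moment calculation deals with the primes outside $S$. Let $q_1$ be the largest divisor of $q$ that is coprime to every $p\in S$, and put
$$
\sigma(f)=q_1^r\,\Prob_{y\bmod q_1}\left(F_f(y;W,0)\equiv0\bmod q_1\right),
$$
where $y$ is uniform in $(\ZZ/q_1\ZZ)[t]_e^s$. This depends only on $f$ modulo $q_1$.

\begin{lemma}\label{l:primes}
The proportion of residue classes $f$ modulo $q_1$ with $\sigma(f)<1/2$ is at most
$$
\varepsilon_P=4\left((1+1/P)^r-1\right).
$$
\end{lemma}

\begin{proof}
We work over $\ZZ/q_1\ZZ$, where $B=0$ and $W$ is a unit. If $f$ is uniform, then the polynomials $h$ and $g_i$ in \eqref{eq:split} are uniform and independent of each other and of $F^*$. Averaging over $h$, we obtain
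$$
\Ex\sigma=1,\qquad \Ex\sigma^2=q_1^r\,\Prob(F_f(y)=F_f(y')),
$$
where $y'$ is an independent copy of $y$. By \eqref{eq:pos}, the last probability is at most $\Prob(\sum_i g_i(y_i-y_i')=0)$. By Lemma \ref{l:triangular} this is at most $\omega^r$, where
$$
\omega=\frac1{q_1}\sum_{a\bmod q_1}\left(\frac{\gcd(a,q_1)}{q_1}\right)^L\leq\frac1{q_1}\sum_{m\mid q_1}m^{1-L}\leq\frac{1+1/P}{q_1}.
$$
Here we used that every divisor $m>1$ of $q_1$ exceeds $P$. The result now follows from Chebyshev's inequality.
\end{proof}

We continue with a lower bound for the localised count.

\begin{lemma}\label{l:first}
For $f\in\cN(H)$, we have $Z_f^{\mathrm{loc}}\gg\sigma(f)R^{-r}$.
\end{lemma}

\begin{proof}
Put $m=s(e+1)$ and tile $\RR[t]_e^s\cong\RR^m$ by half-open cubes of side $q$. Let
$$
\mathcal{R}=\{\xi\in\cB : |F_{f/H}(\xi;0,W)|\leq\delta/4\}.
$$
By \eqref{eq:real}, there are $\gg\delta^r(B/q)^m$ cubes meeting $B\mathcal{R}$. All but $O((B/q)^{m-1})$ of them lie in $B\cB$. By homogeneity,
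$$
R^{-1}F_f(y)=F_{f/H}(y/B;W/B,W).
$$
Hence $|F_f(y)|\leq\delta R/3\leq qM/2$ throughout these cubes, since $H$ is large.

Each cube contains one integer point from each residue class modulo $q$, and $F_f(y)\equiv F_f(y;W,0)\bmod q$. By \eqref{eq:padic} and the Chinese remainder theorem, each cube therefore contains $\gg\sigma(f)q^{m-r}$ integer points with $y\equiv y_*\bmod T$ and $F_f(y)\equiv0\bmod q$. At each of them we have $\nu(F_f(y))\geq(2M)^{-r}$. Since $\#\mathcal{Y}\leq B^m$, we conclude that
$$
Z_f^{\mathrm{loc}}\gg\sigma(f)(\delta/q)^rM^{-r}\geq\sigma(f)R^{-r}.\qedhere
$$
\end{proof}

The main estimate of this section is the following variance bound.

\begin{lemma}\label{l:variance}
We have
$$
\sum_{f\in\cN(H)}\left(Z_f-Z_f^{\mathrm{loc}}\right)^2\ll\lambda H^NR^{-2r}.
$$
\end{lemma}

\begin{proof}
Let the coefficients of $f$ be independent with distribution $\cT(\kappa H)$. Every element of $\cN(H)$ occurs with probability $\gg H^{-N}$. Thus it suffices to prove that $\Ex(Z_f-Z_f^{\mathrm{loc}})^2\ll\lambda R^{-2r}$.

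For fixed $f$, let $\mu$ be the distribution of $F_f(y)-W^dh$ as $y$ ranges over $\mathcal{Y}$. By \eqref{eq:split}, $\mu$ is independent of $h$. Since $\nu$ is even, we have
$$
Z_f-Z_f^{\mathrm{loc}}=(\mu-\mu*\nu)(-W^dh).
$$
By Lemma \ref{l:theta}(i), the polynomial $h$ takes each value with probability $O(R^{-r})$. Averaging over $h$ and applying Parseval's identity, we get
\begin{equation}\label{eq:parseval}
\Ex\left(Z_f-Z_f^{\mathrm{loc}}\right)^2\ll R^{-r}\int\Ex|\widehat\mu(\alpha)|^2\left(1-\widehat\nu(\alpha)\right)^2\mathrm{d}\alpha.
\end{equation}

Next we average over the $g_i$, with $F^*$ fixed. If $y'$ is an independent copy of $y$, then
$$
\Ex_g|\widehat\mu(\alpha)|^2=\Ex_{y,y'}\Big(\ee\big(\alpha\cdot(F^*(y)-F^*(y'))\big)\prod_{i=1}^s\Ex_{g_i}\ee\big(W^{d-1}\alpha\cdot g_i(y_i-y_i')\big)\Big).
$$
The coefficients of the $g_i$ are independent copies of the variable $\gamma$ in \eqref{eq:gamma}. Hence the product is non-negative, and we obtain an upper bound by discarding the first factor. The coefficients of $y$ are independent, and each is uniform on a progression of $B/T^2$ terms with difference $T$. Thus the coefficients of $y-y'$ are independent copies of $T\zeta$, and
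\begin{equation}\label{eq:hash}
\Ex|\widehat\mu(\alpha)|^2\leq\Theta(W^{d-1}T\alpha)^s.
\end{equation}

We claim that
\begin{equation}\label{eq:sup}
\Theta(W^{d-1}T\alpha)\left(1-\widehat\nu(\alpha)\right)^2\leq\lambda,
\end{equation}
for all $\alpha$. Since $0\leq\widehat\nu\leq1$, we may suppose that $\Theta(W^{d-1}T\alpha)\geq\lambda$. Then Lemma \ref{l:theta}(iii) and our choice of $q$ give $\|q\alpha_k\|\leq qQ/R$ for every $k$. Hence
$$
1-\widehat\nu(\alpha)\leq2\pi M\sum_{k=0}^{de}\|q\alpha_k\|\leq2\pi r\delta Q=\lambda,
$$
which proves the claim.

We insert \eqref{eq:hash} and \eqref{eq:sup} into \eqref{eq:parseval}, and recall that $s-1\geq s_0$. Multiplication by $W^{d-1}T$ preserves Haar measure on $(\RR/\ZZ)^r$. Therefore
$$
\Ex\left(Z_f-Z_f^{\mathrm{loc}}\right)^2\ll\lambda R^{-r}\int\Theta(\alpha)^{s_0}\,\mathrm{d}\alpha\ll\lambda R^{-2r},
$$
by Lemma \ref{l:theta}(ii).
\end{proof}

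\subsection*{The large degree model}

Here we use fresh notation. Fix $k\geq1$ and let $d\geq2$. Let $\ell$ be a positive multiple of a power of $2$ that exceeds $d$, with $\ell\geq 2d$. Assume that $n+1\geq16(k+1)\ell$, and fix disjoint sets of indices $I_0,\dots,I_k\subset\{0,\dots,n\}$ of size $16\ell$. For each tuple $J=(J_0,\dots,J_k)$ of subsets $J_i\subset I_i$ of size $\ell$, let $\Pi_J$ be the $k$-plane spanned by their indicator vectors. For $i\in\{1,2\}$, put
$$
M_i=\frac1{\#\mathbb{B}_{d,n}}\sum_{V\in\mathbb{B}_{d,n}}\left(\#\{J : \Pi_J\subset V\}\right)^i.
$$

\begin{lemma}\label{l:signs}
We have $M_1>0$ and
$$
\frac{M_2}{M_1^2}\leq1+O_k\left((3/4)^d+2^{-\ell}(2\ell^d)^{\binom{d+k}{k}}\right).
$$
\end{lemma}

\begin{proof}
Let $f$ have independent uniform coefficients $\pm1$. The restriction of $f$ to $\Pi_J$ has a coefficient $X_\ba(J)$ for each $\ba\in\ZZ_{\geq0}^{k+1}$ with $a_0+\dots+a_k=d$. It is the sum of the coefficients of the monomials that have degree $a_i$ in the variables indexed by $J_i$, for every $i$. The number of these monomials is
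$$
m_\ba=\prod_{i=0}^k\binom{\ell+a_i-1}{a_i},\qquad\text{and}\qquad 2^d\leq(\ell/d)^d\leq m_\ba\leq\ell^d.
$$
Any integer $1\leq a\leq d$ has a binary digit $1$ in common with $\ell-1$, so $m_\ba$ is even by Kummer's theorem, as in \cite[Lemma 2.1]{BS}. Write
$$
\beta(m)=2^{-m}\binom{m}{\lfloor m/2\rfloor}=\left(\frac{2}{\pi m}\right)^{1/2}\left(1+O\left(\frac1m\right)\right).
$$
Different vectors $\ba$ involve disjoint sets of monomials, even when $J$ varies. Since $\beta(m)\geq1/(m+1)$, each plane $\Pi_J$ lies in $V_f$ with probability
$$
p=\prod_\ba\beta(m_\ba)\geq(2\ell^d)^{-\binom{d+k}{k}}.
$$

The ratio $M_2/M_1^2$ is the mean of $p^{-2}\Prob(\Pi_J\cup\Pi_{J'}\subset V_f)$ over all pairs $(J,J')$. The proportion of pairs with $\#(J_i\cap J_i')>\ell/2$ for some $i$ is at most $(k+1)2^\ell16^{-\ell/2}$. These pairs contribute at most $(k+1)2^{-\ell}/p$.

For any other pair, let $m_\ba'$ be the number of monomials common to $X_\ba(J)$ and $X_\ba(J')$. Then
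$$
\frac{m_\ba'}{m_\ba}\leq\left(\frac{\ell/2+d}{\ell+d}\right)^d\leq\left(\frac23\right)^d.
$$
Conditioning on the coefficients that appear in $X_\ba(J)$, we find that
$$
\Prob(X_\ba(J)=X_\ba(J')=0)\leq\beta(m_\ba)\beta(m_\ba-m_\ba')=\beta(m_\ba)^2\left(1+O\left((2/3)^d\right)\right).
$$
Taking the product over $\ba$, we see that these pairs contribute at most $1+O_k(d^k(2/3)^d)$, which is satisfactory.
\end{proof}

\section{Proof of the main results}\label{s:proofs}

\begin{proof}[Proof of Theorem \ref{t:curves}]
We may assume that $H$ is an integer. Fix $P$ and $S$ as in Section \ref{s:moments}. We call a subset of $\RR^N\times\prod_{p\in S}\ZZ_p^N$ \emph{elementary} if it is a finite union of products $\prod_v\Omega_v$, with $\Omega_\infty$ bounded and Jordan measurable and each $\Omega_p$ open and compact. Elementary sets are closed under finite unions and differences, and they satisfy $\#\Omega(H)=(\vol\Omega+o(1))H^N$. Moreover, $\Omega(H)$ is asymptotically equidistributed among the residue classes to any fixed modulus coprime to the primes of $S$.

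We first claim that every point $(f_v)$ satisfying the hypotheses of Lemma \ref{l:subspace} has a neighbourhood $\cN$ such that
\begin{equation}\label{eq:claim}
\limsup_{H\to\infty}\frac{\#(\cE(U)\cap\Omega(H))}{H^N}\leq\varepsilon_P\vol\Omega,
\end{equation}
for every elementary set $\Omega\subset\cN$. A change of variables in $\mathrm{GL}_{n+1}(\ZZ)$ acts on forms through $\mathrm{GL}_N(\ZZ)$. It preserves elementary sets, their volumes and the existence of regular zeros, and it replaces $U$ by another basic open set. We may therefore assume that $\Lambda$ is spanned by the first $d+2$ coordinate vectors, and take $\cN$ to be the neighbourhood constructed in Section \ref{s:moments}.

Let $0<\lambda<1$. By Lemma \ref{l:primes}, at most $(\varepsilon_P\vol\Omega+o(1))H^N$ forms $f\in\Omega(H)$ have $\sigma(f)<1/2$. If $f\in\cE(U)\cap\Omega(H)$ has $\sigma(f)\geq1/2$, then \eqref{eq:zero} and Lemma \ref{l:first} give $|Z_f-Z_f^{\mathrm{loc}}|\gg R^{-r}$. By Lemma \ref{l:variance}, there are $O(\lambda H^N)$ such forms, with an implied constant that does not depend on $\lambda$. Letting $H\to\infty$ and then $\lambda\to0$, we obtain \eqref{eq:claim}.

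Let $\mathcal{G}_v$ be the set of forms $f$ over $\QQ_v$ for which $V_f(\QQ_v)$ meets $U_v$. Each $\mathcal{G}_p$ is closed, since $U_p$ is compact. The set $\mathcal{G}_\infty$ is semi-algebraic, so its boundary has measure zero. Consider the compact set
$$
\mathcal{G}=\left(\overline{\mathcal{G}_\infty}\cap[-1,1]^N\right)\times\prod_{p\in S}\left(\mathcal{G}_p\cap\ZZ_p^N\right).
$$
Every form counted in the theorem belongs to $\cE(U)\cap\mathcal{G}(H)$. The points of $\mathcal{G}$ for which $f_\infty$ lies on the boundary of $\mathcal{G}_\infty$, or $\Delta(f_v)=0$ for some $v\in S$, form a compact set of measure zero. This set is contained in an open elementary set $\Omega_0$ of volume at most $1/P$.

Each point of the compact set $\mathcal{G}\setminus\Omega_0$ satisfies the hypotheses of Lemma \ref{l:subspace}. We can therefore cover $\mathcal{G}\setminus\Omega_0$ by finitely many disjoint elementary sets, each of which satisfies \eqref{eq:claim} and has its real projection inside $[-2,2]^N$. Summing over them, we deduce that
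$$
\limsup_{H\to\infty}\frac{\#\{f\in\cE(U) : |f|\leq H,~V_f(\mathbf{A}_\QQ)\cap U\neq\emptyset\}}{H^N}\leq\frac1P+4^N\varepsilon_P.
$$
The left hand side does not depend on $P$, and the right hand side tends to $0$ as $P\to\infty$. This proves Theorem \ref{t:curves}, and with it Theorem \ref{t:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:signs}]
Let $2^j$ be the power of $2$ with $d<2^j\leq2d$. Take $\ell$ to be the least multiple of $2^j$ with $\ell\geq Cd^{k+1}\log d$. If $C$ is large enough in terms of $k$, then $\ell\geq2d$ and
$$
\binom{d+k}{k}\log_2(2\ell^d)\leq\frac\ell2,
$$
for all $d\geq2$. We choose $C_k$ so that $n\geq C_kd^{k+1}\log d$ implies $n+1\geq16(k+1)\ell$. The Cauchy--Schwarz inequality and Lemma \ref{l:signs} now give
$$
r_{d,n}^{(k)}\geq\frac{M_1^2}{M_2}\geq1-O_k\left((3/4)^d+2^{-\ell/2}\right).
$$
Since $2^{-\ell/2}\leq2^{-d}$, the theorem follows.
\end{proof}

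\end{document}
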